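# A classification of bispectral weights: the discrete matrix Bochner problem and the Bochner–Krall problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the complete matrix weights on $\mathbb N_0$, of any size, whose orthogonal polynomials are eigenfunctions of a nondegenerate difference operator of any order. All of them are built from Charlier and Meixner weights. This gives a matrix Leonard theorem for the duality of Eijsvoogel, Morey and Román. The same method proves Magnus's conjecture for positive measures, solving the Bochner–Krall problem in that case.

## 1. Introduction

### 1.1 Previous results

Eijsvoogel, Morey and Román [EMR] define duality for matrix orthogonal polynomials on $\mathbb N_0$. They relate dual families to second order difference operators and construct Charlier-type examples. Their model is Leonard's classification in the scalar case [L]. The underlying question is which weights have orthogonal polynomials that are eigenfunctions of a difference or differential operator.

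These are the best results known to me. Citations are from memory.

* **Matrix difference operators.** There are many constructions [ADM, EMR, B], but no classification, even in order two.
* **Matrix differential operators.** Casper and Yakimov [CY] classify the second order case when the algebra of operators is *full*. Bono Parisi and Pacharoni [BP] showed that fullness can fail.
* **Scalar difference operators of higher order.** Answering a question of Askey, Durán and Durán–de la Iglesia [D, DI] constructed the Krall–Charlier and Krall–Meixner families. No complete list was known.
* **Scalar differential operators of higher order.** This is Krall's problem of 1938. Magnus conjectured that the weight is classical up to masses at the endpoints; see [EKLW]. This was known for compact support [KL]; see also [BRS].

### 1.2 Definitions

Let $M=\mathbb C[x]^N$, and let $F_n\subset M$ consist of the vectors of degree at most $n$. For matrix functions write $A^*(z)=A(\bar z)^*$.

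A *weight* is a function $W$ on $\mathbb Z$ with positive semidefinite $N\times N$ values and finite moments, such that $W(x)=0$ for $x<0$ and $W(x)>0$ for all large $x$. Put
$$\langle f,g\rangle=\sum_x f(x)^*W(x)g(x),\qquad H=\ell^2(W)=\bigoplus_xH_x,\qquad H_x=\mathbb C^N/\ker W(x).$$
We call $W$ *complete* if $M$ is dense in $H$. Exponential decay implies completeness. In the setting of [EMR], completeness is equivalent to dual orthogonality (§5).

Let $E_n=F_n\ominus F_{n-1}$, with orthogonal projection $e_n$. The columns of the monic orthogonal polynomial $P_n$ span $E_n$.

A *difference operator* is a finite sum $D=\sum_jA_j(x)S^j$ with matrix polynomial coefficients, where $Sf(x)=f(x+1)$. The eigenvalue equations $DP_n=P_n\Lambda_n$ say that $D$ preserves every $E_n$. Conjugate transposition gives the right-acting convention of [EMR].

An operator on $M$ is *spectral* if it is symmetric and $M$ is the direct sum of its eigenspaces, each of finite dimension. We call $W$ a **Bochner weight** if some spectral difference operator preserves every $E_n$.

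Finite multiplicity replaces Leonard's condition of distinct eigenvalues. Without it, the direct sum of a Charlier weight and an arbitrary weight would qualify. By Lemma 2.3, any operator with nonsingular leading coefficient suffices, whether or not it is symmetric.

Let $R=R^*$ denote a matrix polynomial with $\det R\not\equiv0$ such that **$R^{-1}$ has only simple poles**. A weight is **pure** if it has one of the following forms on $\mathbb N_0$.

* **(C)** $W(x)=a^xR(x)/x!$, where $a>0$ and the poles of $R^{-1}$ lie in $\mathbb N_0$.
* **(M)** $W(x)=c^x\,\Gamma(x+\beta)R(x)/x!$, where $0<c<1$, $\beta\in\mathbb R\setminus\mathbb Z$, and the poles lie in $\mathbb N_0\cup(-\beta-\mathbb N_0)$.
* **(G)** $W(x)=c^xR(x)$ for all large $x$, where $0<c<1$ and the poles lie in $\mathbb Z$. For every $x$,
$$\ker W(x)+\ker\big(c^xR(x)-W(x)\big)=\mathbb C^N.$$

Its *type* is $(\mathrm C,a)$, $(\mathrm M,c,\beta\bmod\mathbb Z)$ or $(\mathrm G,c)$. Type G is the Meixner type with integer $\beta$.

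### 1.3 New results

**Theorem 1.** *Let $W$ be a complete weight.*

**(a)** *$W$ has a spectral difference operator if and only if*
$$W=T^*(W_1\oplus\dots\oplus W_k)\,T,\tag{1}$$
*where $T\in GL_N(\mathbb C[x])$ and the $W_i$ are pure weights of distinct types.*

**(b)** *Given (1), let $\pi_i=T^{-1}\Pi_iT$, where $\Pi_i$ is the $i$-th block projection. Let $\mathcal B$ be the algebra generated by all $\pi_i$ and $e_n$. Then $W$ is a Bochner weight if and only if it has a representation (1) such that, for some $d$,*
$$\mathcal BF_n\subset F_{n+d}\quad\text{for all }n.\tag{2}$$

**(c)** *Every pure weight is a Bochner weight and a Darboux transform of a classical weight. Precisely, let $p_n$ be the scalar Charlier or Meixner polynomials of the same type specified in §4.1. There is a matrix difference operator $V$, whose adjoint is also a difference operator, with $V(p_nI)=P_nC_n$ and $C_n$ invertible for all large $n$.*

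No fullness hypothesis is made. Part (c) shows, for example, that $a^xT^*T/x!$ is a Bochner weight for *every* $T\in GL_N(\mathbb C[x])$. The Charlier family of [EMR] has this form.

Different types can be coupled. Take any diagonal matrix of Charlier and Meixner weights, and $T=\left(\begin{smallmatrix}I&xB\\0&I\end{smallmatrix}\right)$ with $B$ constant. The space $T^{-1}(F_{n+1}\oplus F_n)$ is stable under the $\pi_i$ and lies between $F_n$ and $F_{n+1}$. So (2) holds with $d=1$.

**Corollary 2 (matrix Leonard theorem).** *Let $W$ be positive definite on $\mathbb N_0$. Suppose $(P_n)$ has a dual family satisfying the dual orthogonality relations of [EMR]. Then $W=T^*W_\circ T$ with $T\in GL_N(\mathbb C[x])$, where $W_\circ$ is a direct sum of scalar Charlier weights and blocks*
$$c^x\,\Gamma(x+\beta)R(x)/x!.$$
*In each block, $0<c<1$, $\beta\in(\mathbb R\setminus\mathbb Z)\cup\{1\}$, and $R$ is a matrix polynomial whose inverse has only simple poles, all in $-\beta-\mathbb N_0$.*

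**Corollary 3.** *Let $N=1$; completeness is not assumed. The orthogonal polynomials of a weight $W$ are eigenfunctions of a nonscalar difference operator if and only if $W$ is, on $\mathbb N_0$, a constant multiple of one of*
$$\frac{a^x}{x!}\prod_{u\in Z_1}(x-u),\qquad \frac{c^x\Gamma(x+\beta)}{x!}\prod_{u\in Z_1}(x-u)\prod_{u\in Z_2}(x+\beta+u),\qquad \mathbf 1_{x\notin Z_1}\,c^x\prod_{u\in Z_3}(x-u).$$
*Here $a,c,\beta$ are as in (C), (M), (G), and $Z_1,Z_2\subset\mathbb N_0$ and $Z_3\subset\mathbb Z$ are finite.*

The first two families are those of [D, DI]. Durán also found examples of the third kind. The completeness of the list is new.

**Theorem 4 (Bochner–Krall problem).** *Let $\mu$ be a positive measure on $\mathbb R$ with infinite support and finite moments. Its orthogonal polynomials are eigenfunctions of a differential operator of finite positive order if and only if, up to scaling and an affine change of variable, $\mu$ is one of*

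* $e^{-x^2}dx$ *on* $\mathbb R$;
* $x^\alpha e^{-x}dx+m\delta_0$ *on* $[0,\infty)$;
* $(1-x)^\alpha(1+x)^\beta dx+m\delta_1+m'\delta_{-1}$ *on* $[-1,1]$.

*Here $\alpha,\beta>-1$ and $m,m'\ge0$, with $m=0$ unless $\alpha\in\mathbb N_0$, and $m'=0$ unless $\beta\in\mathbb N_0$.*

Sufficiency in Theorem 4 is classical without masses and is due to Koekoek and Koekoek [KK] with masses. We prove necessity.

**Scope.** Theorem 1 does not determine the least order of the operator. Thus Corollary 2 is a necessary condition for a three-term dual family, while the equivalences concern arbitrary order. I do not treat signed measures or differential operators with $N>1$.

## 2. Three lemmas

**Lemma 2.1.** *Let $M$ have an inner product for which $x$ is symmetric. Let $D$ be spectral, and let $\mathcal A$ be the unital algebra generated by $x$ and $D$.*

1. *$M$ is a finite orthogonal sum of simple $\mathcal A$-modules.*
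2. *If a linear functional $\varphi$ satisfies $\varphi\circ p(D)=0$ for a polynomial $p\ne0$, then $\varphi=\langle h,\cdot\rangle$ for some $h\in M$.*
3. *If $D$ extends to $M'\supset M$ with $\dim M'/M<\infty$, then each element of $M'$ is killed by a nonzero real polynomial in $D$.*

*Proof.* A submodule is the sum of its intersections with the finite-dimensional eigenspaces. It therefore has an orthogonal complement in $M$, which is again a submodule. Induction on the rank over $\mathbb C[x]$ gives (1).

In (2), $\varphi$ vanishes on all but finitely many eigenspaces. For (3), first apply the characteristic polynomial of $D$ on $M'/M$, and then a polynomial killing the resulting element of $M$. Multiply by the conjugate polynomial to make it real. ∎

Part (2) drives the paper. Each unwanted singularity or zero of the weight will produce such a functional that no polynomial represents.

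**Lemma 2.2.** *Let $\Omega\subset\mathbb C$ be a finite union of sets $\xi+\mathbb N_0$, and let $c_{z,l}$ decay exponentially in $\operatorname{Re}z$. If*
$$\sum_{z\in\Omega}\sum_{l=0}^mc_{z,l}\,g^{(l)}(z)=0$$
*for all polynomials $g$, then all $c_{z,l}$ vanish.*

*Proof.* The function $\sum c_{z,l}t^le^{zt}$ is holomorphic in a half-plane $\operatorname{Re}t<\epsilon$, with $\epsilon>0$. Its Taylor series at $0$ vanishes, so it is zero.

Suppose $\rho$ is the least value of $\operatorname{Re}z$ carrying a nonzero coefficient. Multiply by $e^{-\rho t}$ and let $t\to-\infty$. Then a nonzero finite sum $\sum q_j(t)e^{i\theta_jt}$, with polynomials $q_j$ and distinct real $\theta_j$, tends to zero. This is impossible. ∎

Applied to $Wu$ with $u\perp M$, the lemma shows that exponentially decaying weights are complete.

Write $\operatorname{ad}X=[X,x]$. An operator on $M$ satisfies $\operatorname{ad}X=jX$ exactly when $XS^{-j}$ commutes with $x$, that is, when $X=A(x)S^j$. Hence the difference operators with shifts $|j|\le r$ form the kernel of $\prod_{|j|\le r}(\operatorname{ad}-j)$. Each component $D_j=A_jS^j$ is obtained from $D$ by a polynomial in $\operatorname{ad}$. This use of commutators follows Duistermaat–Grünbaum and [CY].

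**Lemma 2.3.** *Suppose $D=\sum_{|j|\le r}A_jS^j$ preserves every $E_n$, with $r\ge1$ and $\det A_r\not\equiv0$. Then $W$ is a Bochner weight.*

*Proof.* The adjoint $D^\dagger$ exists on each $E_n$, hence on $M$. Since $(\operatorname{ad}X)^\dagger=-\operatorname{ad}X^\dagger$, it is a difference operator with shifts $|j|\le r$.

For all but finitely many $t$ with $|t|=1$, the coefficient of $S^r$ in $tD+t^{-1}D^\dagger$ has nonzero determinant. This symmetric operator is diagonalizable on each $E_n$. A polynomial eigenvector with a given eigenvalue is determined by $2r$ consecutive values at large integers. So the multiplicities are finite. ∎

## 3. Necessity in Theorem 1

Let $W$ be complete and let $D=\sum A_jS^j$ be spectral.

### Step 1. Pointwise symmetry

We show that the usual symmetry equations [ADM] hold:
$$W(x)A_j(x)=A_{-j}(x+j)^*W(x+j)\qquad(x\in\mathbb Z).\tag{3}$$

The operator $D$ has an orthonormal eigenbasis in $H$, so it is essentially self-adjoint. Let $u$ be supported at one large integer $x$. For $f\in M$ we have $\langle u,Df\rangle=\langle h,f\rangle$, where
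$$h(x+j)=W(x+j)^{-1}A_j(x)^*W(x)u(x).$$
Hence there are $f_n\in M$ with $f_n\to u$ and $Df_n\to h$. Convergence in $H$ implies pointwise convergence at large integers. Thus $h(x+j)=A_{-j}(x+j)u(x)$, which is (3) for large $x$.

The difference $Y_j(x)$ of the two sides of (3) is now finitely supported. Symmetry gives $\sum_{x,j}f(x)^*Y_j(x)g(x+j)=0$ for all $f,g\in M$. Interpolation gives $Y_j=0$.

This argument applies to every symmetric diagonalizable difference operator, whatever its multiplicities.

By (3), $D_j$ induces maps $H_{x+j}\to H_x$, with adjoints induced by $D_{-j}$. Reindexing the absolutely convergent sums $\langle u,D_jg\rangle$ gives $\langle u,Dg\rangle=\langle Du,g\rangle$ whenever $u,Du\in H$ and $g\in M$. Lemma 2.1(2) and completeness yield:

> **(R)** If $u,Du,D^2u,\ldots\in H$ and $p(D)u=0$ for a real polynomial $p\neq0$, then $u\in M$.

### Step 2. Reduction to a simple module

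Decompose $M$ by Lemma 2.1(1). The summands are free over $\mathbb C[x]$. Their projections commute with $x$, so they are matrix polynomials, and they satisfy (3) by Step 1. A change of basis in $GL_N(\mathbb C[x])$ therefore makes both $W$ and $D$ block diagonal. Each block is a complete weight with a spectral operator.

Direct sums of pure weights of one type are pure. In type M one first equalizes the parameters by replacing $(\beta,R)$ with $(\beta-1,(x+\beta-1)R)$ repeatedly.

It remains to prove that **if $M$ is simple, then $W$ is pure**. We assume simplicity in Steps 3–6.

### Step 3. The weight is hypergeometric

The finitely supported vectors form an $\mathcal A$-module $H_{\rm fin}$. We claim it is simple.

A submodule is the sum of its intersections with the $H_x$. The orthogonal projection $\Phi$ onto its closure acts site by site and commutes with every $D_j$. By (R), $\Phi M\subset M$. Simplicity gives $\Phi M=0$ or $M$, and density gives $\Phi=0$ or $1$. This proves the claim.

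Grade $\mathcal A=\bigoplus\mathcal A_j$ by the power of $S$. Simplicity of $H_{\rm fin}$ implies that $\mathcal A_0$ acts irreducibly on each nonzero $H_x$, and that $\mathcal A_1\ne0$.

Apply Burnside's theorem at one large integer. It gives matrix polynomials $B_1,\dots,B_{N^2}\in\mathcal A_0$ whose values span all matrices there, and hence at all large integers. Their adjoints $B_i^\dagger$ lie in $\mathcal A_0$. By (3), $Y=W(x)$ solves
$$YB_i(x)=B_i^\dagger(x)^*Y\qquad(1\le i\le N^2).$$
For large $x$ and any solution $Y$, the matrix $W(x)^{-1}Y$ commutes with all matrices. So the solution space is one-dimensional. The system has polynomial coefficients, and therefore $W(x)/\operatorname{tr}W(x)$ is rational for large $x$.

A nonzero element of $\mathcal A_1$ and its adjoint give an equation
$$W(x)A(x)=C(x+1)^*W(x+1),\qquad A\ne0.$$
Hence $\operatorname{tr}W(x+1)/\operatorname{tr}W(x)$ agrees, for large $x$, with a real rational function $\rho(x)$. Finiteness of all moments forces $0\le\rho(\infty)<1$.

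Factoring $\rho$, we find that $W$ agrees at large integers with
$$\mathbf W(z)=c^z\prod_i\Gamma(z+\beta_i)^{m_i}\,R(z).$$
Here $c>0$, $R$ is rational with $\det R\not\equiv0$, the $\beta_i$ are distinct modulo $\mathbb Z$, and $m_i\in\mathbb Z\setminus\{0\}$. Moreover,
$$\sum m_i<0,\qquad\text{or}\qquad\sum m_i=0\ \text{ and }\ c<1.\tag{4}$$
In particular, $\mathbf W$ decays exponentially as $\operatorname{Re}z\to+\infty$, uniformly in horizontal strips.

After division by the scalar factor, (3) is a rational identity at large integers. Therefore
$$\mathbf W(z)A_j(z)=A_{-j}^*(z+j)\mathbf W(z+j)\qquad(z\in\mathbb C).\tag{5}$$

### Step 4. Only three scalar factors occur

Suppose $m_i=-m<0$. For $f,g\in M$ define
$$\varphi_f(g)=\sum_{z\in-\beta_i+\mathbb Z}\operatorname*{Res}_{\zeta=z}\frac{f^*(\zeta)\mathbf W(\zeta)g(\zeta)}{(\zeta-z)^m}.$$
The terms vanish far to the left, where $\mathbf W$ has zeros of order $m$. They decay exponentially to the right.

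Equation (5) and a shift of the summation index give $\varphi_f(Dg)=\varphi_{Df}(g)$. By Lemma 2.1(2),
$$\varphi_f=\langle h,\cdot\rangle\quad\text{for some }h\in M.\tag{6}$$

Take $f$ constant and nonzero. Far to the right, the coefficient of $g^{(m-1)}(z)$ in $\varphi_f(g)$ is $f^*\mathbf W(z)/(m-1)!\ne0$. But the right side of (6) involves only values of $g$ at integers. Lemma 2.2 forces $m=1$ and $\beta_i\in\mathbb Z$.

By (4), after absorbing rational factors, $\mathbf W$ is one of
$$\text{(C)}\ \frac{a^zR(z)}{\Gamma(z+1)},\qquad \text{(M)}\ \frac{c^z\Gamma(z+\beta)R(z)}{\Gamma(z+1)},\qquad \text{(G)}\ c^zR(z),$$
with $0<c<1$ and $\beta\notin\mathbb Z$. Since $\rho$ is real, $\bar\beta\equiv\beta \pmod{\mathbb Z}$, so $\beta$ is real. Consequently $R=R^*$.

### Step 5. Poles and initial values

Let $s(z)=\sin\pi(z+\beta)$ in case M, and $s=1$ otherwise. The function $s\mathbf W$ has finitely many poles. By (5), the set $\{f\in M:s\mathbf Wf\text{ is entire}\}$ is a nonzero submodule. Hence
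$$s\mathbf W\ \text{ is entire}.\tag{7}$$

In cases C and M, (6) and Lemma 2.2 now give $\mathbf W(x)f(x)=W(x)h(x)$ for all integers $x$. Large $x$ shows that $h=f$. Thus $W=\mathbf W$ on $\mathbb Z$.

In case G, the function $W'=\mathbf W-W$ on $\mathbb Z$ satisfies (3) and vanishes for large $x$. The image of $\bigoplus_x\ker W'(x)$ in $H_{\rm fin}$ is therefore a nonzero submodule, so it is all of $H_{\rm fin}$.

In all three cases we conclude that
$$\ker W(x)+\ker(\mathbf W-W)(x)=\mathbb C^N\qquad(x\in\mathbb Z).\tag{8}$$
The ranges of these two Hermitian matrices thus meet only in zero. It follows that
$$\ker\mathbf W(x)=\ker W(x)\cap\ker(\mathbf W-W)(x).\tag{9}$$

### Step 6. Zeros

The function $\Theta(z)=\sin(\pi z)\mathbf W(z)^{-1}$ has finitely many poles. We prove that it has none.

Let $\mathcal O_z$ denote the holomorphic $\mathbb C^N$-valued germs at $z$, and set
$$M'=\{f\in\mathbb C(x)^N: f\in\mathcal O_z+\Theta\mathcal O_z\ \text{ for every }z\in\mathbb C\}.$$
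By partial fractions,
$$M'/M\cong\bigoplus_z(\mathcal O_z+\Theta\mathcal O_z)/\mathcal O_z,$$
which has finite dimension. Equation (5) gives $A_j(z)\Theta(z+j)=(-1)^j\Theta(z)A_{-j}^*(z+j)$. So $D$ preserves $M'$.

For $f\in M'$ and $x\in\mathbb Z$, write $f=f_1+\Theta f_2$ with $f_1,f_2\in\mathcal O_x$. Let $\hat f(x)\in H_x$ be the class of $f_1(x)$. This is well defined: if $f_1=-\Theta f_2$, then $\mathbf W(x)f_1(x)=0$, and (9) applies.

The map $f\mapsto\hat f$ commutes with $D$. Also $\hat f(x)=f(x)$ for large $x$, so $\hat f\in H$. Lemma 2.1(3) and (R) give $\hat f\in M$. Thus the rational function $f$ agrees with a polynomial at all large integers, and $f\in M$. Hence $M'=M$, which means that
$$\sin(\pi z)\mathbf W(z)^{-1}\ \text{ is entire}.\tag{10}$$

In case M, lower $\beta$ by an integer so that all poles of $\mathbf W$ lie in $-\beta-\mathbb N_0$. In cases C and M, $\mathbf W$ vanishes at the negative integers. Together with (7), this shows that $R$ is a polynomial in every case. Condition (10) is exactly the stated condition on the poles of $R^{-1}$. With (8), $W$ is pure.

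This proves necessity in (a).

### Step 7. Condition (2)

Return to general $M$, and suppose that $D$ preserves every $E_n$. The projections $\pi_i$ constructed in Step 2 commute with $D$, so $\mathcal B$ preserves each eigenspace.

The matrix $\Lambda_n$ of $D$ on $F_n/F_{n-1}\cong\mathbb C^N$ is polynomial in $n$. For each $\lambda$, the polynomial $n\mapsto\det(\Lambda_n-\lambda)$ is nonzero, because multiplicities are finite. Its degree has a bound $\nu$ independent of $\lambda$. So each eigenspace meets at most $\nu$ of the $E_n$ nontrivially.

Each $\pi_i$ raises degrees by at most $t=\max_i\deg\pi_i$. If a product $e_{n_q}\pi_{i_q}\cdots\pi_{i_1}e_{n_0}$ is nonzero on an eigenspace, its indices $n_0,\dots,n_q$ take at most $\nu$ values and rise by at most $t$ at each step. Thus (2) holds with $d=\nu t$. ∎

## 4. Sufficiency in Theorem 1

### 4.1 Comparison with a scalar weight

Let $W$ be pure. Its defining formula gives a meromorphic function $\mathbf W$ satisfying (7)–(10). According to its type, put
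$$\mathbf w(z)=\frac{a^z}{\Gamma(z+1)},\qquad \frac{c^z\Gamma(z+\beta_0)}{\Gamma(z+1)},\qquad c^z(z+1),$$
where $\beta_0>0$ and $\beta_0\equiv\beta\pmod{\mathbb Z}$. Let $w=\mathbf w$ on $\mathbb N_0$ and $w=0$ on the negative integers. This is a classical Charlier or Meixner weight, with monic orthogonal polynomials $p_n$.

Call a difference operator $V:\mathbb C[x]\to M$ *adjointable* if it has an adjoint $V^\dagger$, for $w$ and $W$, that is a difference operator.

**Lemma 4.1.** *There are finitely many adjointable $V_\alpha,U_\alpha$ with $\sum_\alpha V_\alpha U_\alpha^\dagger=1$.*

This is a dual-basis argument, in the spirit of Smith and Stafford's Morita equivalences for differential operators on curves.

*Proof.* For $j\in\mathbb Z$ and a rational column $v$, put
$$\tilde v(z)=\mathbf W(z)v(z)/\mathbf w(z+j),$$
which is rational. Call $v$ *$j$-admissible* if $v$ and $\tilde v$ are polynomials and
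$$W(x)v(x)=w(x+j)\tilde v(x)\qquad(x\in\mathbb Z).\tag{11}$$
In that case $V=vS^j$ is adjointable, with $V^\dagger=S^{-j}\tilde v^*$. If $u$ is also $j$-admissible and $U=uS^j$, then $VU^\dagger$ is multiplication by $v\tilde u^*$.

Equation (11) is automatic for large $|x|$. For polynomial $v$ and fixed $j$, admissibility therefore imposes conditions at finitely many real points. Each condition holds if $v$ vanishes there to sufficiently high order.

The span of all products $v\tilde u^*$, over all $j$, is a $\mathbb C[x]$-module. Let $\mathfrak a$ be the ideal of polynomials $q$ such that $qI$ belongs to it. We show that $\mathfrak a$ has no common zero.

First take $j=0$ and a suitable real polynomial $q$ with only real zeros. Let $v$ and $u$ run through corresponding columns of $qI$ and $q\mathbf w\mathbf W^{-1}$. Summing gives $q^2\in\mathfrak a$. So there is no nonreal common zero.

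Now fix $z_0\in\mathbb R$, and let $O$ be the ring of rational functions regular at $z_0$. We claim that $O^N$ has a $\mathbf W$-orthogonal basis $(v_b)$ whose members are of the following kinds. The last column gives a point at which $(\mathbf w,w)$ has the same behaviour.

| Point $z_0$ | Order of $v_b^*\mathbf Wv_b$ | Relation at $z_0$ | Matching point $y$ |
|---|---|---|---|
| integer | $0$ | $Wv_b=\mathbf Wv_b$ | $0$ |
| integer | $1$ | $Wv_b=0$ | $-1$ |
| integer, type G only | $0$ | $Wv_b=0$ | $-2$ |
| noninteger | $0$ | none | large $y\in z_0+\mathbb Z$ |
| in $-\beta+\mathbb Z$, type M only | $-1$ | none | $-\beta_0$ |

For integer $z_0$, put $X^0=\ker\mathbf W(z_0)$. Choose complements $X^+$ and $X^-$ of $X^0$ in $\ker(\mathbf W-W)(z_0)$ and $\ker W(z_0)$, respectively. By (8) and (9), $\mathbb C^N=X^+\oplus X^-\oplus X^0$, orthogonally for $\mathbf W(z_0)$. In types C and M, $X^-=0$.

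Choose orthogonal bases of $X^\pm$ and any basis of $X^0$. Apply Gram–Schmidt over $O$, using the vectors from $X^\pm$ as pivots. This changes no values at $z_0$. The Gram matrix of the remaining vectors vanishes at $z_0$. By (10), it is $z-z_0$ times a matrix invertible at $z_0$. Diagonalize the value of that matrix and apply Gram–Schmidt again.

For noninteger $z_0$, use the same procedure with $X^0$ the kernel and $X^+$ any complement. Apply it to $(z-z_0)\mathbf W$ if the type is M and $z_0\in-\beta+\mathbb Z$, and to $\mathbf W$ otherwise. This proves the claim.

For each $b$ take $j=y-z_0$. If $(v_b')$ is the dual basis, then
$$\tilde v_b=t_bv_b',\qquad t_b=\frac{v_b^*\mathbf Wv_b}{\mathbf w(z+j)}\in O^\times.$$
The table also gives (11) at $z_0$ when $z_0$ is an integer. Hence all $qv_b$ are admissible for some real polynomial $q$ with $q(z_0)\ne0$. Finally, $t_b=t_b^*$ and
$$\sum_bt_b^{-1}v_b\tilde v_b^*=I.$$
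Clearing denominators gives an element of $\mathfrak a$ that is nonzero at $z_0$. Therefore $1\in\mathfrak a$. ∎

### 4.2 Rational dependence on the degree

We use two standard facts about Charlier and Meixner polynomials. There is a symmetric difference operator $L$ with $Lp_n=np_n$. Also,
$$xp_n=p_{n+1}+b_np_n+c_np_{n-1},$$
where $b_n$ and $c_n$ are polynomials in $n$. Consequently
$$J=\tfrac12\big([L,x]+[L,[L,x]]\big)$$
and $J^\dagger$ are difference operators, with $Jp_n=p_{n+1}$ and $J^\dagger p_n=c_np_{n-1}$.

Assume (1). Let $p_n^i$ and $L_i$ be the scalar data for $W_i$, and put $h_n^i=\|p_n^i\|^2$. Applying Lemma 4.1 to each block gives
$$\sum_\alpha V_\alpha U_\alpha^\dagger=1\quad\text{on }M,\tag{12}$$
where each pair $V_\alpha,U_\alpha$ maps into a single $\pi_iM$. For such an operator $V$, the notation $Vp_n$ means $Vp_n^i$.

From now on, sequences in $n$ are considered for large $n$. Let $\mathcal R$ be the $\mathbb C(n)$-span of the sequences $Vp_n$, where $V$ is adjointable and maps into some $\pi_iM$. The operators $J$ and $J^\dagger$ show that $\mathcal R$ is stable under $n\mapsto n\pm1$. Call a sequence of subspaces *rational* if it is spanned by finitely many members of $\mathcal R$.

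Call a sequence of polynomials $f_n$ *tame* if $\deg f_n\le n+O(1)$ and, for each fixed $l\in\mathbb Z$, the coefficient of $x^{n+l}$ is eventually rational in $n$. The recurrence shows that $p_n$ is tame, by induction on the distance from the leading coefficient. Difference operators preserve tameness, so all members of $\mathcal R$ are tame.

Introduce rescaled inner products
$$\langle f,g\rangle_n=\sum_i\langle\pi_if,\pi_ig\rangle/h_n^i.$$
If $u\in\mathcal R$ and $f$ is tame, then $\langle u_n,f_n\rangle_n$ is rational in $n$. Indeed, $\langle Vp_n,f_n\rangle_n$ is the coefficient of $p_n$ in $V^\dagger f_n$. It is found from a triangular system of fixed size with rational entries.

Rational sequences of subspaces are therefore closed under sums and under the $\pi_i$. They are also closed under orthogonal projection onto one another and under relative orthogonal complements, both taken for $\langle\cdot,\cdot\rangle_n$.

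Let $E_m^{(n)}=F_m\ominus F_{m-1}$ for $\langle\cdot,\cdot\rangle_n$, with projection $e_m^{(n)}$.

**Lemma 4.2.** *For each fixed $l$, the sequence $E_{n+l}^{(n)}$ is rational.*

*Proof.* Let $s$ bound the degree increase of all operators in (12) and their adjoints. Put $m=n+l$.

If $f\in E_m^{(n)}$, then $U_\alpha^\dagger f$ has degree at most $m+s$ and is orthogonal to polynomials of degree less than $m-s$. By (12),
$$E_m^{(n)}\subset X_m:=\operatorname{span}\{V_\alpha p_j:|j-m|\le s\}.$$
The space $X_m$ lies in $F_{m+2s}$ and is orthogonal to $F_{m-2s-1}$. Inside it, $E_m^{(n)}$ is defined by two sets of conditions: the coefficients of $x^{m+1},\dots,x^{m+2s}$ vanish, and the vector is orthogonal to $x^j\mathbb C^N$ for $m-2s\le j<m$. This is a linear system of fixed size over $\mathbb C(n)$. ∎

### 4.3 Construction of the operator

Assume (2), and put
$$G_n=\mathcal BF_n,\qquad K_n=G_n\ominus G_{n-1}.$$

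These spaces do not change when the inner products on the $\pi_iM$ are rescaled. To see this, note that a finite-dimensional subspace is $\mathcal B$-invariant exactly when it is invariant under the $\pi_i$ and its orthogonal projection preserves every $F_m$. For a subspace invariant under the $\pi_i$, that projection is unaffected by rescaling. We may therefore compute $G_n$, $G_{n-1}$ and $K_n$ using $\langle\cdot,\cdot\rangle_n$.

Start from $X=F_n$ or $X=F_{n-1}$ and iterate
$$X\longmapsto X+\sum_i\sum_{l=0}^de_{n+l}^{(n)}\pi_iX.$$
By (2), this reaches $G_n$ or $G_{n-1}$, respectively, within $N(d+1)$ steps.

At each step write $X=F_{n-1}\oplus Y$ orthogonally. The only parts of $F_{n-1}$ that contribute to the new $Y$ are the $E_{n-l}^{(n)}$ with $1\le l\le\max_i\deg\pi_i$. By Lemma 4.2, $Y$ remains rational at every step. Hence $K_n$ is rational.

Apply Gram–Schmidt in each $\pi_iK_n$. Clear denominators, and absorb polynomials in $n$ into the operators by using $L_i$. We obtain finitely many adjointable operators $V_b$, each mapping into one $\pi_{i(b)}M$, such that the $V_bp_n$ form an orthogonal basis of $K_n$ for $n\ge n_0$. Increasing $n_0$ if needed, the functions
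$$\nu_b(n)=\|V_bp_n\|^2/h_n^{i(b)}$$
are rational and positive for $n\ge n_0$.

Choose a nonconstant real polynomial $\lambda$ such that each $g_b=\lambda/\nu_b$ is a polynomial vanishing at $0,\dots,n_0-1$. Define the difference operator
$$D=\sum_bV_b\,g_b(L_{i(b)})\,V_b^\dagger.$$
Expanding $V_b^\dagger f$ in the scalar orthogonal polynomials gives
$$D=\sum_{n\ge n_0}\lambda(n)\operatorname{proj}_{K_n}.$$
Thus $D$ is spectral. Each $K_n$ is $\mathcal B$-invariant, so $D$ commutes with all $e_m$. This proves sufficiency in (b).

For a pure weight, take $k=1$. Then (2) holds with $d=0$, and $K_n=E_n$. Compose each $V_b$ with $\prod_{n<n_0}(L-n)$. The resulting operator $V=(V_1,\dots,V_N)$ proves (c).

Finally, given any representation (1), choose a spectral operator $D^{(i)}$ for each $W_i$. Then $T^{-1}\big(\bigoplus_iD^{(i)}\big)T$ is spectral for $W$. This proves sufficiency in (a) and completes the proof of Theorem 1. ∎

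## 5. Proofs of the corollaries

**Proof of Corollary 2.** By [EMR, §3.2], a dual family gives an operator $A_1S+A_0+A_{-1}S^{-1}$ with rational coefficients and $\det A_1\not\equiv0$ that has the $P_n$ as eigenfunctions. Its components are obtained by polynomials in $\operatorname{ad}$, so they preserve $M$. Hence the coefficients are polynomials, and Lemma 2.3 applies.

In our convention, the dual orthogonality relations of [EMR, §3.3] read
$$\sum_nP_n(x)\langle P_n,P_n\rangle^{-1}P_n(y)^*=0\qquad(x\ne y\in\mathbb N_0).$$
They say that the projection of $H$ onto $\overline M$ is a multiplication operator. That projection fixes the constant vectors, so this happens exactly when it is the identity. Thus $W$ is complete, and Theorem 1 applies.

Since $W>0$ on $\mathbb N_0$, a block of type G equals $c^xR(x)$ on all of $\mathbb N_0$. This is the case $\beta=1$. In no block does $R^{-1}$ have a pole in $\mathbb N_0$.

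In a block of type C, $\det R$ is therefore constant, and $R>0$ on $\mathbb R$. The matrix Fejér–Riesz theorem states that a matrix polynomial positive on $\mathbb R$ equals $Q^*Q$ for a square matrix polynomial $Q$. Here $\det Q$ must be constant, so $Q$ can be absorbed into $T$. ∎

**Proof of Corollary 3.** A nonscalar operator preserving degrees involves a nonzero shift. Replacing it by its adjoint if necessary, we may apply Lemma 2.3. This gives a spectral $D$ with $A_r\ne0$ and $r\ge1$.

The identity $D_r^\dagger=D_{-r}$ implies that the formal moment series $\phi(t)=\sum_n\langle1,x^n\rangle t^n/n!$ satisfies
$$e^{rt}A_r(\partial_t)\phi=A_{-r}^*(\partial_t)\phi.$$
The leading coefficient of this equation is $\gamma e^{rt}-\gamma'$, with $(\gamma,\gamma')\ne(0,0)$. It vanishes at most simply at $0$. So $0$ is at worst a regular singular point, and $\phi$ converges.

Thus $W$ decays exponentially and is complete. Theorem 1 now applies, and the listed weights are exactly the scalar pure weights. ∎

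## 6. Proof of Theorem 4

Let $D=\sum_{l=0}^ra_l\partial^l$ have the orthogonal polynomials of $\mu$ as eigenfunctions, with $r\ge1$ and $a_r\ne0$. Applying $D$ to monomials shows that its coefficients are polynomials.

Taking its real or imaginary part, we may assume that $D$ is real, and hence symmetric. Its eigenspaces have dimension at most $r$. So $D$ is spectral, and $M=\mathbb C[x]$ is simple by Lemma 2.1(1). Write $\mu(f)=\int f\,d\mu$ and
$$\{f,g\}=f\,Dg-g\,Df,\qquad \mathcal S=\operatorname{span}\{\{f,g\}:f,g\in M\}.$$

### Step 1. Every functional killing $\mathcal S$ is a multiple of $\mu$

Let $\varphi$ kill $\mathcal S$. Lemma 2.1(2) applies to $g\mapsto\varphi(fg)$. It gives a linear map $\Phi:M\to M$ with $\varphi(fg)=\mu(g\,\Phi f)$.

This map commutes with $x$ and $D$. It is thus multiplication by a polynomial, and it preserves a nonzero finite-dimensional eigenspace. So it is a constant. In particular, $\mathcal S$ has codimension one in $M$.

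### Step 2. The density

The first order equation in this step is known; see [EKLW]. Put $a=a_r$ and $b=2a_{r-1}/r$. The operator
$$X=\operatorname{ad}^{r-1}(D)/r!=a\partial+b/2$$
is symmetric or skew. Since $[X,x]=a$ is symmetric and nonzero, $X$ is skew. Hence $\mu(ag'+bg)=0$ for all $g\in M$.

Taking $g=x^n$ shows that, for large $n$,
$$|\mu(x^n)|\le Cn\max_{l<n}|\mu(x^l)|.$$
So $\int e^{\epsilon|x|}d\mu<\infty$ for some $\epsilon>0$. The Fourier transform of $(a\mu)'-b\mu$ is then analytic near $\mathbb R$ and has zero Taylor series at $0$. Therefore $(a\mu)'=b\mu$ as distributions. The same reasoning shows that complex measures with an exponential moment are determined by their moments.

On each component of $\mathbb R\setminus\{a=0\}$, the measure $\mu$ has a density solving $(aw)'=bw$. Its remaining part consists of atoms at zeros of $a$.

The nonzero solutions are constant multiples of branches of $e^{Q}\prod_c(x-c)^{\gamma_c}$, with $Q$ rational. Let $\Sigma\subset\mathbb C$ be the finite set where they are not meromorphic. At such a point, $Q$ has a pole or $\gamma_c\notin\mathbb Z$.

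Let $Y^t$ denote the formal transpose, and put $Y^\sharp=w^{-1}Y^tw$. Then $x^\sharp=x$ and $X^\sharp=-X$. So $\sharp$ agrees with the $\mu$-adjoint on the real algebra generated by $x$ and $X$. That algebra contains each $a^l\partial^l$, by induction, and hence contains $a^rD$. Taking adjoints gives $Da^r=D^\sharp a^r$, so $D=D^\sharp$. Lagrange's identity now gives
$$w\,Df=D^t(wf),\qquad w\{f,g\}=\big(B(wf,g)\big)',\tag{13}$$
where $B$ is a bilinear differential expression with polynomial coefficients. For rational $f$ and $g$, the quotient $B(wf,g)/w$ is rational.

For $c\in\mathbb C\setminus\Sigma$, the set $\{f\in M:wf\text{ is holomorphic at }c\}$ is a nonzero submodule by (13). So **$w$ has no poles outside $\Sigma$**.

### Step 3. The support is one interval

Let $w$ be a nonzero density on one of the components. By (13), $B(wf,g)$ has an integrable derivative, so it has finite limits at both ends.

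At an infinite end the limit is zero, because $w$ times a rational function is integrable there. At an end in $\Sigma$ it is also zero. Indeed, $\gamma_c$ and the principal part of $Q$ are real at a real point. So at a real point of $\Sigma$, $w$ times a rational function cannot have a finite nonzero one-sided limit.

At a real zero $c\notin\Sigma$ of $a$, write the left and right densities as $k_-w_c$ and $k_+w_c$, with $w_c$ a nonzero holomorphic solution. Integrating (13) expresses $0=\mu(\{f,g\})$ as a sum, over the real zeros of $a$, of
$$(k_--k_+)B(w_cf,g)(c)+\mu(\{c\})\,\{f,g\}(c).\tag{14}$$
The first term is absent for $c\in\Sigma$. Each expression depends only on finite jets of $f$ and $g$ at $c$. By interpolation, each vanishes separately.

By Step 1, $\delta_c$ does not kill $\mathcal S$. So an atom can occur only where $c\notin\Sigma$ and $k_-\ne k_+$.

Choose a component with nonzero density. Extend it across all points $c\notin\Sigma$ with $k_-=k_+$. This gives an open interval $I$ with an analytic density $w$. At each finite endpoint $c$ of $I$, the preceding discussion and (14) give a constant $\kappa_c$ such that
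$$\lim_{x\to c}B(wf,g)=\kappa_c\{f,g\}(c),\tag{15}$$
with $\kappa_c=0$ if $c\in\Sigma$.

Thus $w\mathbf 1_Idx$, plus suitable multiples of $\delta_c$ at the endpoints, kills $\mathcal S$. By Step 1 and uniqueness of moments, it equals $\mu$. Hence **$\mu$ is $w\mathbf 1_Idx$ plus possible atoms at those endpoints of $I$ that are not in $\Sigma$.**

### Step 4. There are no extra zeros

Suppose that $w$ has a zero of order $m\ge1$ at a point $c\in\mathbb C\setminus\Sigma$ that is not an endpoint of $I$. By (13), $D$ preserves
$$M'=(x-c)^{-m}\mathbb C[x].$$

For $f\in M'$, the measure $f\mu$ has an exponential moment. Moreover, $\mu(\{f,g\})=0$ for all $g\in M$. Indeed, $B(wf,g)$ is analytic on $I$, and its limits at infinite ends and at ends in $\Sigma$ vanish as before. At the other endpoints, (15) still holds, because it involves only finite jets and $f$ is regular there.

Lemma 2.1(3) and (2) now show that $f\mu$ has the same moments as $h\mu$ for some polynomial $h$. Therefore $f=h$. This is false for $f=(x-c)^{-1}$, so no such zero exists.

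### Step 5. The classical Pearson equation

Let $Z$ consist of $\Sigma$ and the finite endpoints of $I$. Put
$$q=\prod_{c\in Z}(x-c)^l,\qquad v=qw,$$
where $l\ge1$ is large. Since $\mathcal S$ has codimension one, $\tau q\in\mathcal S$ for some nonzero $\tau$ of degree at most one. Write $\tau q=\sum_i\{f_i,g_i\}$. Then (13) gives
$$(\sigma v)'=\tau v,\qquad \sigma v=\sum_iB(wf_i,g_i),$$
with $\sigma$ a nonzero rational function.

We claim that $\sigma$ is a polynomial vanishing on $Z$.

* Outside $Z$, the function $\sigma v$ is holomorphic and $v\ne0$ by Step 4. So $\sigma$ is regular.
* At an endpoint $c\notin\Sigma$, (15) gives $(\sigma v)(c)=\kappa_c(\tau q)(c)=0$. Hence $\sigma v=\int_c^x\tau v$ vanishes to higher order than $v$, and $\sigma(c)=0$.
* At $c\in\Sigma$, the function $v'/v$ has a multiple pole or a simple pole with noninteger residue. So $\tau=\sigma'+\sigma v'/v$ has order at most $\operatorname{ord}_c\sigma-1$. Again $\sigma(c)=0$.

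If $s=\deg\sigma\ge3$, then
$$v'/v=(\tau-\sigma')/\sigma=-s/x+O(x^{-2})\qquad(x\to\infty).$$
When $Z\ne\emptyset$, a large $l$ excludes this for all $s\ge3$, since $v'/v=w'/w+l|Z|/x+O(x^{-2})$. When $Z=\emptyset$, it is impossible because $v'/v$ is a polynomial. Hence $\deg\sigma\le2$.

If $I$ is bounded, the roots of $\sigma$ are its two endpoints. Solving $v'/v=(\tau-\sigma')/\sigma$ shows that $w$ is a Jacobi weight.

If $I$ is unbounded, finiteness of all moments excludes $v'/v=O(1/x)$, so $\deg\sigma\le1$. If $I$ is a half-line, $\sigma$ vanishes at its endpoint, and $w$ is a Laguerre weight. If $I=\mathbb R$, then $\deg\sigma=1$ would give $v'/v=\kappa+O(1/x)$, which is incompatible with rapid decay at both ends. So $\sigma$ is constant, $Z$ is empty, and $w$ is Gaussian.

Positivity and integrability make the endpoint exponents real and greater than $-1$. By Step 3, an atom can occur only at an endpoint outside $\Sigma$, where the exponent lies in $\mathbb N_0$. This is the list in Theorem 4. ∎
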